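# Directed and degree-constrained models percolate at bounded mean degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Peierls bound whose constants do not depend on the degrees of the underlying graph. It applies to directed models and requires no independence, positive association or finite energy. It follows that every strongly Rayleigh model, such as the $k$-neighbor graph or a determinantal process, percolates once its mean out-degree exceeds an absolute constant, on every transitive digraph of superlinear growth whose out-degree is at least its in-degree. We also answer the truncation question for oriented long-range percolation on $\mathbb Z^d$. Finally, we show that constrained-degree percolation has an infinite cluster for a universal degree bound, and that the contact process survives at rate $C/\Delta$ on every infinite connected $\Delta$-regular graph. The proof combines a random contraction process with Hall's marriage theorem.

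## 1. Introduction

Peierls' contour argument is the basic tool for showing that a directed or dependent model percolates. It is robust, but it needs a high density of open edges. It is poorly suited to sparse models, in which a vertex has many potential neighbors and connects to a few of them. On a graph of degree $\Delta$ there can be $\Delta^{n}$ connected sets of size $n$ through a given vertex, while sealing off such a set costs only a constant per vertex.

Many familiar models are of this kind. In the *$k$-neighbor graph* [JKLT23], every vertex sends arcs to $k$ uniformly chosen neighbors. This is one of the *degenerate random environments* of Holmes and Salisbury [HS14]. In *constrained-degree percolation* [LSS+20], edges are offered in random order and accepted as long as all degrees stay below a given bound. Oriented long-range percolation and the contact process on graphs of large degree are further examples.

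Coupier, Henry, Jahnel and Köppl [CHJK24] proved that the $2$-neighbor graph percolates on $\mathbb Z^2$. They observed that such models have had to be treated one at a time, and asked which notion of low variability favors percolation. Bäumler et al. [BJK+25] then found a comparison principle for models in which vertices choose independently, and Liu, Xiang and Zou [LXZ26] extended the two-neighbor theorem to all $\mathbb Z^d$.

The work closest to ours is that of Hartarsky, Severo and Teixeira [HST26]. They show that weighted isoperimetry implies percolation for *independent, undirected* edges. In particular, they prove the conjecture of Easo and Hutchcroft [EH23] that $p_c\le C/\Delta$ on transitive graphs of superlinear growth.

We remove both independence and undirectedness. In their place we assume one inequality, which says that the model is neither much more likely to leave a cut empty, nor much more likely to contain given edges, than a Poisson model. This gives a single percolation criterion for all the models above. It also covers models with dependence of infinite range. The constants are universal but not optimal: we do not recover the value $k=2$ on $\mathbb Z^d$, and the finer ordering of planar thresholds conjectured in [CHJK24] remains open.

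Section 2 contains the results and an outline of the proof. Section 3 introduces the contraction process, and Section 4 proves the main theorem. Strongly Rayleigh models are treated in Section 5, and the two dynamical models in Section 6. The Appendix contains the proofs of the auxiliary lemmas and two examples.

## 2. Setting, main results and discussion

### 2.1. Setting

A *network* is a countably infinite, locally finite graph $(V,E)$ with weights $c\colon E\to(0,\infty)$. The weight of a set of edges is the sum of their weights. An *arc* is an oriented edge. For $S\subset V$, let $\partial S$ be the set of edges with exactly one endpoint in $S$, and let $\partial^+S$ be the set of arcs leaving $S$.

A *model* is an arbitrary random set $\omega$ of arcs, called open. In an undirected model, the two orientations of an edge are open together. Let $\bar\omega$ be the set of edges that are open in at least one direction. The *forward cluster* of $o$ is the set of vertices reachable from $o$ along open arcs, and $o\rightsquigarrow\infty$ means that it is infinite. We call $S$ *sealed* if no arc of $\partial^+S$ is open.

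Our hypothesis, with a parameter $\lambda\ge1$, is that for all finite $S\subset V$ and all finite $F\subset E\setminus\partial S$,

$$
\mathbb P(S\text{ is sealed},\ F\subset\bar\omega)\le e^{-c(\partial S)}\prod_{e\in F}\lambda c(e). \tag{H$_\lambda$}
$$

A random set $\omega$ is *strongly Rayleigh* if, for every finite $A$, the polynomial $\mathbb E\prod_{a\in\omega\cap A}z_a$ has no zero with all $z_a$ in the open upper half-plane. Examples are independent arcs, the $k$-neighbor graph, the $2dp$-neighbor graph of [CHJK24], and determinantal processes with Hermitian kernel; see [BBL09]. The class is closed under independent thinning.

A *host* is a locally finite, vertex-transitive digraph without loops or repeated arcs that has two further properties:

- its out-degree $\Delta$ is at least its in-degree;
- its underlying graph is connected, and the balls satisfy $\limsup_r|B(r)|/r=\infty$.

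Every undirected connected transitive graph of superlinear growth is a host, with each edge read as two arcs.

### 2.2. Results

**Theorem 2.1 (Peierls bound).** *Let $\lambda\ge1$, and let $\psi_0,\psi_1,\ldots\ge2$ be such that $c(\partial S)\ge\psi_j$ whenever $2^j\le|S|<2^{j+1}$. Assume that*

$$
\Sigma:=\sum_{j\ge0}\frac{\log(2\lambda\psi_j)}{\psi_j}\le\frac18 .
$$

*Then every model satisfying* (H$_\lambda$) *has, for every vertex $o$,*

$$
\mathbb P(o\rightsquigarrow\infty)\ge1-\sum_{j\ge0}e^{-\psi_j/2}\ge\frac78 .
$$

We will use the theorem in the following form. For a power of two $m\ge1$, put $I_m(s)=s^{1/3}$ if $s<m$, and $I_m(s)=(s/m)^{1/3}$ if $s\ge m$.

**Corollary 2.2.** *For every $\lambda\ge1$ there is $M_\lambda<\infty$ with the following property. If* (H$_\lambda$) *holds and, for some power of two $m$, every finite nonempty $S$ satisfies $c(\partial S)\ge M_\lambda I_m(|S|)$, then $\mathbb P(o\rightsquigarrow\infty)\ge7/8$.*

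*Proof.* Take $\psi_j=MI_m(2^j)$. Each value $M2^{i/3}$ occurs at most twice, so $\Sigma\to0$ as $M\to\infty$, uniformly in $m$. ∎

All constants in the remaining results are absolute.

**Theorem 2.3 (Transitive digraphs).** *There is $k_0$ such that the following holds on every host. If $\omega$ is strongly Rayleigh and each arc is open with probability at least $k_0/\Delta$, then $\mathbb P(o\rightsquigarrow\infty)\ge7/8$. In particular, the $k$-neighbor graph percolates whenever $k_0\le k\le\Delta$.*

The theorem also covers undirected strongly Rayleigh models, with $2k_0$ in place of $k_0$. Indeed, orienting each open edge by a fair coin preserves the strongly Rayleigh property.

On $\mathbb Z^d$ we can allow arbitrary marginals. For $p\colon\mathbb Z^d\setminus\{0\}\to[0,1]$, let

$$
Q(p)=\sum p(z)p(z'),
$$

where the sum runs over ordered pairs of linearly independent vectors.

**Theorem 2.4 (Lattice models without symmetry).** *There is $Q_0$ such that the following holds for every $d\ge2$. Let $p$ have finite support and $Q(p)\ge Q_0$. If $\omega$ is strongly Rayleigh and $\mathbb P((x,x+z)\in\omega)=p(z)$ for all $x,z$, then $\mathbb P(o\rightsquigarrow\infty)\ge7/8$.*

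**Corollary 2.5 (Oriented truncation).** *Open each arc $(x,x+z)$ of $\mathbb Z^d$ independently with probability $p(z)$. Assume that $\sum_zp(z)=\infty$ and that the support of $p$ is not contained in a line through the origin. Then there is $R<\infty$ such that the open arcs of length at most $R$ percolate.*

This includes oriented percolation in dimension $1+1$, with arcs $(x,t)\to(x\pm n,t+1)$ and any non-summable sequence of probabilities. The oriented question was studied in [ELV16, AHLV17], where it was answered under additional assumptions on the dimension or on the sequence. To our knowledge, the general case was open.

In constrained-degree percolation with bound $\kappa$, each edge rings once, at an independent exponential time of mean one. It opens at that time if both endpoints have fewer than $\kappa$ open edges.

**Theorem 2.6 (Constrained degrees).** *There are $\kappa_0$ and $C$ such that the following holds on every undirected host. For every $\kappa\ge\kappa_0$, a given vertex lies in an infinite open cluster at time $C/\Delta$ with probability at least $7/8$.*

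Hypercubic lattices were treated in [LSS+20, HdL22].

**Theorem 2.7 (Contact process).** *There is $\beta_0$ such that the contact process with recovery rate $1$ and infection rates $\beta_0P(x,y)$ survives from a single site with probability at least $7/8$, in each of the following cases.*

*(a) $P$ is the transition matrix of simple random walk on an infinite, connected, $\Delta$-regular simple graph.*

*(b) $P(x,y)=P(y-x)$ is a finitely supported probability distribution on $\mathbb Z^d\setminus\{0\}$, with $d\ge1$.*

In case (a), the critical rate per edge therefore lies between the branching bound $1/\Delta$ and $\beta_0/\Delta$. Neither transitivity nor expansion is assumed. For nearest-neighbor and spread-out kernels on $\mathbb Z^d$, bounds of this order are classical [HL78, BDS89].

### 2.3. Discussion

#### 2.3.1. Independent models

For independent undirected edges, Theorem 2.1 is a statement of the same type as the main result of [HST26], and we claim no novelty in that case. The $k$-neighbor graph on an *undirected* host can also be handled by combining [HST26] with the comparison of [BJK+25]. That route does not apply to directed hosts or to models in which different vertices interact.

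#### 2.3.2. Balance

The assumption on the in-degree of a host cannot be dropped. Orient the $3$-regular tree towards one end. Then replace each vertex by $n$ copies, and each arc by all $n^2$ arcs between the copies. This digraph is transitive and grows exponentially. However, forward paths run through a single chain of finite layers, so independent arcs do not percolate at any density below one.

#### 2.3.3. Variability

A common way to express that a process is less variable than Poisson is to bound its void probabilities and its moments separately [BY13]. For degree-free results this is not enough, and the joint bound (H$_\lambda$) is needed.

Let $G_n$ be obtained from the hexagonal lattice as follows. Replace each vertex by a clique of size $3n$ and each edge by a matching of size $n$, so that every vertex lies on exactly one matching edge. This is a host of degree $3n$, modeled on an example in [EH23].

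**Proposition 2.8 (Limits of the criterion).**

*(i) For large $n$, the $3$-neighbor graph on $G_n$ does not percolate. Hence an integer $k_0$ in Theorem 2.3 must be at least $4$.*

*(ii) Fix $M>0$ and put $c\equiv M/(3n)$. For large $n$, there is an undirected model on $G_n$ with only finite clusters such that, for every finite edge set $F$,*

$$
\mathbb P(F\cap\bar\omega=\emptyset)\le e^{-c(F)}\qquad\text{and}\qquad\mathbb P(F\subset\bar\omega)\le\prod_{e\in F}4c(e).
$$

We do not know whether the $4$-neighbor graph percolates on every host with $\Delta\ge4$.

### 2.4. Strategy of proof of Theorem 2.1

We compare the model with an auxiliary process that repeatedly merges the smallest block of a partition with a random neighboring block. This is Borůvka's order of merging, with the random edge choice that Karger used to count cuts [KS96]. The idea of controlling a Peierls sum by realizing the contours as disjoint events of an auxiliary model is taken from Easo, Severo and Tassion [EST25].

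There are two obstacles.

- The usual contour around a finite cluster has too much entropy. We fill the holes of the cluster using only the open edges and an independent, sparse spanning tree. This yields a sealed set $S$ such that both $S$ and its complement are connected by *rare* edges.
- The auxiliary process may be very unlikely to produce $S$. This happens when it meets blocks whose boundary lies mostly in $\partial S$. By Hall's theorem, each such block forces the presence of its own rare edge. So the model pays essentially the same price as the auxiliary process.

No exploration of $\omega$ and no sprinkling are involved, which is why (H$_\lambda$) suffices.

## 3. The contraction process

Throughout Sections 3 and 4, the hypotheses of Theorem 2.1 are in force. Put $h(d)=\log(2\lambda d)/d$. On $[2,\infty)$, the function $h$ is decreasing and satisfies $h(d)\ge1/d$.

Fix a finite set $\Lambda\ni o$. Identify all vertices outside $\Lambda$ to a single root $\dagger$, deleting loops and keeping parallel edges. Write $W=\Lambda\cup\{\dagger\}$. The boundary of a set $S\subset\Lambda$ is unchanged by this identification.

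Start with the partition of $W$ into singletons. As long as some block does not contain $\dagger$, perform the following step.

1. Let $C$ be a smallest block not containing $\dagger$, with ties broken by a fixed rule. Call $C$ *active*.
2. Choose an edge $e\in\partial C$ with probability $c(e)/c(\partial C)$.
3. Merge $C$ with the block at the other end of $e$.

The chosen edges form a spanning tree $T$ of $W$. We take the process to be independent of $\omega$.

Say that a block $C$ has *scale* $j$ if $2^j\le|C|<2^{j+1}$. An active block either joins the root or at least doubles in size. Therefore

$$
\text{each vertex lies in at most one active block of each scale.} \tag{1}
$$

**Lemma 3.1.** *For every set $F$ of edges of $W$, we have $\mathbb P(F\subset T)\le\prod_{e\in F}c(e)$.*

*Proof.* Give each edge $e\in T$ the label $(x,j)$, where $x$ is its endpoint in the active block at the step where $e$ is chosen, and $j$ is the scale of that block. By (1), a label designates at most one step. Whether a step is designated is determined by the earlier choices.

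Prescribe a label $(x_e,j_e)$ for each $e\in F$, and consider the following running product, started from $1$. At the step designated for $e$, multiply by $\psi_{j_e}/c(e)$ if $e$ is chosen, and by $0$ otherwise. A step designated for two edges thus contributes $0$.

At its designated step, $e$ is chosen with conditional probability at most $c(e)/\psi_{j_e}$. So the product is a supermartingale. Hence all edges of $F$ are chosen with their prescribed labels with probability at most $\prod_{e\in F}c(e)/\psi_{j_e}$. Now sum over the labels and use $2\sum_j1/\psi_j\le2\Sigma\le1$. ∎

Let $U=\bar\omega\cup T$, viewed as a connected spanning subgraph of $W$. We split $F$ into a part contained in $\bar\omega$ and a part contained in $T$. Then (H$_\lambda$) and Lemma 3.1 give, for $S\subset\Lambda$ and $F$ disjoint from $\partial S$,

$$
\mathbb P(S\text{ is sealed},\ F\subset U)\le e^{-c(\partial S)}\prod_{e\in F}2\lambda c(e). \tag{2}
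$$

## 4. Proof of Theorem 2.1

### 4.1. The hull of a finite cluster

For $o\in S\subset\Lambda$, let $\mathcal E_S$ be the event that $S$ is sealed and that both $S$ and $W\setminus S$ induce connected subgraphs of $U$.

**Lemma 4.1.** *If the forward cluster $K$ of $o$ is contained in $\Lambda$, then $\mathcal E_S$ occurs for some $S$.*

*Proof.* Delete the vertices of $K$ from $U$. Let $R$ be the component of $\dagger$ in the remaining graph, and put $S=W\setminus R$. Then $K\subset S\subset\Lambda$, and $R$ is connected in $U$.

Every edge of $U$ between $S$ and $R$ has its $S$-endpoint in $K$. An open arc leaving $S$ would therefore start in $K$ and end outside $K$, which is impossible. So $S$ is sealed.

Finally, $K$ is connected in $\bar\omega$. A path in $U$ from a vertex of $S$ to $\dagger$ must visit $K$ before it leaves $S$. Hence $S$ is connected in $U$. ∎

The main estimate is the following.

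**Proposition 4.2.** *For $o\in S\subset\Lambda$,*

$$
\mathbb P(\mathcal E_S)\le e^{-c(\partial S)/2}\;\mathbb P(S\text{ is active at some step}).
$$

We first show how it implies the theorem.

*Proof of Theorem 2.1.* By (1), at most one set of each scale that contains $o$ is ever active. Lemma 4.1 and Proposition 4.2 thus give

$$
\mathbb P(K\subset\Lambda)\le\sum_{j\ge0}e^{-\psi_j/2}\le\sum_{j\ge0}\frac1{\psi_j}\le\frac18 .
$$

Let $\Lambda$ increase to $V$. ∎

### 4.2. Runs

Fix $S$. We may assume that $S$ and $W\setminus S$ are connected in the network, since otherwise $\mathcal E_S$ is empty.

A *run* is a possible initial sequence $e_1,\dots,e_n$ of choices of the contraction process, with $n\ge0$, such that no $e_t$ lies in $\partial S$ and $S$ is active at step $n+1$. A run determines the active blocks $C_1,\dots,C_n$. Put

$$
d_t=c(\partial C_t),\qquad b_t=c(\partial C_t\cap\partial S),\qquad a_t=d_t-b_t .
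$$

As long as no edge of $\partial S$ has been chosen, every block lies in $S$ or in $W\setminus S$. An active block other than $S$ is a proper subset of its side, because it does not contain $\dagger$. By connectedness, it has a boundary edge outside $\partial S$.

Consequently, if we restrict each choice to the edges outside $\partial S$, the process continues until $S$ becomes active. The numbers $q(e_1,\dots,e_n)=\prod_tc(e_t)/a_t$ therefore form a probability distribution on runs, and

$$
\mathbb P(S\text{ is active at some step})\ge\sum_{\text{runs}}q(e_1,\dots,e_n)\prod_{t=1}^n\frac{a_t}{d_t}. \tag{3}
$$

In the next lemma, the run is a fixed deterministic sequence. It is unrelated to the tree $T$ that enters $U$.

**Lemma 4.3.** *For every run and every $I\subset\{1,\dots,n\}$,*

$$
\mathbb P(\mathcal E_S)\le e^{-c(\partial S)}\prod_{t\in I}2\lambda a_t .
$$

*Proof.* We claim that on $\mathcal E_S$ there are *distinct* edges $f_t\in U\cap(\partial C_t\setminus\partial S)$, for $t\in I$. Given the claim, the lemma follows by summing (2) over all choices of these edges.

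By Hall's theorem, it suffices to show that for every $J\subset I$ the set

$$
E_J=U\cap\bigcup_{t\in J}(\partial C_t\setminus\partial S)
$$

has at least $|J|$ elements. Suppose that it has fewer. Counting linear equations, we find real numbers $(\alpha_t)_{t\in J}$, not all zero, such that

$$
g=\sum_{t\in J}\alpha_t\mathbf 1_{C_t}
$$

takes equal values at the two ends of each edge of $E_J$. The same holds automatically for every other edge of $U\setminus\partial S$. On $\mathcal E_S$, the function $g$ is therefore constant on $S$ and constant on $W\setminus S$.

Let $t$ be the smallest index with $\alpha_t\ne0$. Exactly one endpoint of $e_t$ lies in $C_t$, while every later block contains both endpoints or neither. So $g$ changes by $\pm\alpha_t$ along $e_t$. Since $e_t\notin\partial S$, this is a contradiction. ∎

### 4.3. Proof of Proposition 4.2

Fix a run, and apply Lemma 4.3 with $I=\{t:b_t>d_t/2\}$.

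For $t\in I$ we have $2b_t/d_t\ge1$, so

$$
2\lambda a_t=\frac{a_t}{d_t}\,e^{\log(2\lambda d_t)}\le\frac{a_t}{d_t}\,e^{2b_th(d_t)} .
$$

For $t\notin I$ we use $(1-x)^{-1}\le e^{2x}$ on $[0,1/2]$, and obtain

$$
1=\frac{a_t}{d_t}\Big(1-\frac{b_t}{d_t}\Big)^{-1}\le\frac{a_t}{d_t}\,e^{2b_t/d_t}\le\frac{a_t}{d_t}\,e^{2b_th(d_t)} .
$$

By (1), an edge lies in the boundary of at most two active blocks of each scale. Since $h$ is decreasing,

$$
\sum_{t=1}^nb_th(d_t)=\sum_{e\in\partial S}c(e)\sum_{t:\,e\in\partial C_t}h(d_t)\le2\Sigma\,c(\partial S).
$$

Combining these bounds gives, for every run,

$$
\mathbb P(\mathcal E_S)\le e^{-(1-4\Sigma)c(\partial S)}\prod_{t=1}^n\frac{a_t}{d_t}.
$$

Average this inequality under $q$, and use (3) together with $\Sigma\le1/8$. ∎

## 5. Strongly Rayleigh models

### 5.1. Verification of the hypothesis

We use two facts about a strongly Rayleigh subset of a finite set [BBL09, Theorems 4.9 and 4.19]. It is negatively associated. Moreover, its law conditioned on having $k$ elements is stochastically increasing in $k$, over the possible values of $k$.

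For an arc $a$, write $p(a)=\mathbb P(a\in\omega)$. We extend $p$ additively to sets of arcs.

**Lemma 5.1.** *If $\omega$ is strongly Rayleigh and $A,Z$ are disjoint finite sets of arcs, then*

$$
\mathbb P(A\subset\omega,\ Z\cap\omega=\emptyset)\le e^{-p(Z)/2}\prod_{a\in A}2p(a).
$$

*Proof.* Let $Y=|\omega\cap(A\cup Z)|$. By the second fact, $\mathbb P(A\subset\omega\mid Y)$ is a non-decreasing function of $Y$. It is therefore negatively correlated with $2^{-Y}$, and

$$
2^{-|A|}\,\mathbb P(A\subset\omega,\ Z\cap\omega=\emptyset)\le\mathbb E\big[\mathbf 1_{A\subset\omega}2^{-Y}\big]\le\mathbb P(A\subset\omega)\,\mathbb E\,2^{-Y}.
$$

Negative association bounds the last two factors by $\prod_{a\in A}p(a)$ and $\prod_{a\in Z}(1-p(a)/2)$, respectively. ∎

**Proposition 5.2.** *Let $\omega$ be a strongly Rayleigh set of arcs of an infinite, locally finite graph. Assume that at every vertex the mean out-degree is at least the mean in-degree. If, for some power of two $m$, every finite nonempty $S$ satisfies $p(\partial^+S)\ge4M_8I_m(|S|)$, then $\mathbb P(o\rightsquigarrow\infty)\ge7/8$.*

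*Proof.* Put $c(\{x,y\})=(p(x,y)+p(y,x))/4$, and discard the edges of weight zero. Summing the degree assumption over $S$ shows that the arcs leaving $S$ have at least as much $p$-mass as those entering $S$. Hence

$$
\tfrac14\,p(\partial^+S)\le c(\partial S)\le\tfrac12\,p(\partial^+S).
$$

Apply Lemma 5.1 with $Z=\partial^+S$, and sum over the orientations $A$ of $F$. This gives (H$_8$), and Corollary 2.2 applies. ∎

### 5.2. Proofs of Theorems 2.3 and 2.4

The geometric input consists of two lemmas, which are proved in the Appendix.

**Lemma 5.3.** *There is an absolute constant $a>0$ such that, for every host, there is a power of two $m$ with $|\partial^+S|\ge a\Delta I_m(|S|)$ for all finite nonempty $S$. Here $|\partial^+S|$ counts arcs of the host.*

**Lemma 5.4.** *For finite $S\subset\mathbb Z^d$, let $n_z(S)=|\{x\in S:x+z\notin S\}|$. If $z$ and $z'$ are linearly independent, then $n_z(S)\,n_{z'}(S)\ge|S|$.*

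*Proof of Theorem 2.3.* After independent thinning, we may assume that every arc is open with probability exactly $k_0/\Delta$. Then $p(\partial^+S)\ge ak_0I_m(|S|)$ by Lemma 5.3. Proposition 5.2 applies once $ak_0\ge4M_8$. ∎

*Proof of Theorem 2.4.* The mean in-degree and the mean out-degree are equal. By Lemma 5.4,

$$
p(\partial^+S)^2=\Big(\sum_zp(z)n_z(S)\Big)^2\ge Q(p)\,|S| .
$$

Apply Proposition 5.2 with $m=1$ and $Q_0=(4M_8)^2$. ∎

*Proof of Corollary 2.5.* Choose linearly independent $z_1,z_2$ in the support of $p$. Every nonzero vector is linearly independent of at least one of them. So, for large $R$, the restriction $p_R$ of $p$ to vectors of length at most $R$ satisfies

$$
Q(p_R)\ge\min\{p(z_1),p(z_2)\}\sum_zp_R(z).
$$

The right-hand side diverges as $R\to\infty$, and Theorem 2.4 applies. ∎

## 6. Proofs of Theorems 2.6 and 2.7

In both models, edges can be lost at a sparse set of vertices. The following lemma, proved in the Appendix, controls this loss.

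**Lemma 6.1.** *Let $Z$ be a finite set of edges with weights $w$. For each vertex $v$, let $j_v$ be the total weight of the edges of $Z$ at $v$, and assume that $j_v\le D$. Let $B$ be a random vertex set with $\mathbb P(X\subset B)\le\eta^{|X|}$ for all finite $X$. If $\eta e^D\le1/4$, then*

$$
\mathbb E\exp\Big(\sum_{v\in B}j_v\Big)\le e^{w(Z)/2}.
$$

### 6.1. Constrained-degree percolation

Put $M=4M_8/a$ and $t=M/\Delta$. Call an edge *available* at time $s$ if it has not rung before $s$ and each of its endpoints has seen fewer than $\kappa$ rings before $s$. Let $\bar\omega$ consist of the edges that ring by time $t$ while available. All these edges are open in the constrained-degree model at time $t$.

We verify (H$_8$) for $c\equiv t/4$ and $\kappa$ large. By Lemma 5.3 and Corollary 2.2, this proves Theorem 2.6.

Fix $S$ and $F$, and put $Z=\partial S$. All edges of $F$ ring by time $t$ with probability at most $t^{|F|}$. Condition on their ringing times, and write $\mathbb P'$ for the conditional law.

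Let $H$ be the integral over $[0,t]$ of the number of available edges of $Z$. It is the compensator of the number of edges of $Z$ that ring while available. The set $S$ is sealed exactly when this number is zero. The associated exponential martingale thus gives

$$
\mathbb E'\big[\mathbf 1_{S\text{ sealed}}\,e^{H}\big]\le1 .
$$

Let $B$ be the set of vertices that see at least $\kappa$ rings by time $t$. Define $j_v\le M$ as in Lemma 6.1, with $w\equiv t$. If $S$ is sealed, every edge of $Z$ with no endpoint in $B$ is available throughout $[0,t]$. Hence $H\ge t|Z|-\sum_{v\in B}j_v$ on this event, and the Cauchy–Schwarz inequality yields

$$
\mathbb P'(S\text{ is sealed})\le e^{-t|Z|/2}\Big(\mathbb E'\exp\sum_{v\in B}j_v\Big)^{1/2}. \tag{4}
$$

We have $B\subset B_1\cup B_2$, where:

- $B_1$ is the set of vertices incident to at least $\kappa/2$ edges of $F$;
- $B_2$ is the set of vertices incident to at least $\kappa/2$ edges outside $F$ that ring by time $t$.

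Since $|B_1|\le4|F|/\kappa$, we get $\sum_{v\in B_1}j_v\le|F|$ for $\kappa\ge4M$.

Next, let $Y$ be the number of edges outside $F$ that touch a finite set $X$ and ring by time $t$. Then $\mathbb E'e^Y\le e^{2M|X|}$, and $X\subset B_2$ forces $Y\ge\kappa|X|/4$. So Lemma 6.1 applies to $B_2$ with $\eta=e^{2M-\kappa/4}$, as soon as $\kappa\ge12M+6$.

By (4), we conclude that

$$
\mathbb P(S\text{ is sealed},\ F\subset\bar\omega)\le(\sqrt e\,t)^{|F|}\,e^{-t|Z|/4},
$$

which implies (H$_8$). ∎

### 6.2. The contact process

In both cases of Theorem 2.7, the matrix $P$ is doubly stochastic. Put $M=4M_4$ and $\delta=M/\beta_0$. On $V\times\mathbb Z$, give the arc $(x,n)\to(y,n+1)$ the weight

$$
J=MP(x,y)+M\mathbf 1_{x=y},
$$

and keep only the arcs of positive weight. Every site has in-weight and out-weight $2M$. Give each underlying edge the weight $c=J/4$, so that $c(\partial S)=J(\partial^+S)/2$.

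**The model.** We use the graphical construction. For $x\ne y$, call the arc *marked* if there is an infection arrow from $x$ to $y$ during $[n\delta,(n+1)\delta)$. For $x=y$, mark it using an extra independent coin with success probability $1-e^{-M}$. In this way the arcs are marked independently, with probabilities $1-e^{-J}$.

Let $B$ be the set of sites $(x,n)$ such that $x$ has a recovery mark during $[(n-1)\delta,(n+1)\delta]$. Let $\omega$ consist of the marked arcs with no endpoint in $B$. An infinite $\omega$-path from $(o,0)$ gives an infinite infection path from $o$ at time $0$.

**The hypothesis.** The set $B$ is independent of the marks on the arcs. Sites whose time coordinates have the same parity belong to $B$ independently. Hence $\mathbb P(X\subset B)\le(2\delta)^{|X|/2}$.

Choose $\beta_0$ so large that $\sqrt{2\delta}\,e^{2M}\le1/4$. Lemma 6.1, applied to $\partial^+S$ with $w=J$ and $D=2M$, gives

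$$
\mathbb P(S\text{ is sealed},\ F\subset\bar\omega)\le\prod_{e\in F}J(e)\cdot\mathbb E\exp\Big(-J(\partial^+S)+\sum_{v\in B}j_v\Big)\le e^{-c(\partial S)}\prod_{e\in F}4c(e).
$$

This is (H$_4$).

**Isoperimetry.** By Corollary 2.2 with $m=1$, it remains to show that

$$
b:=J(\partial^+S)/M\ge\tfrac12|S|^{1/3}.
$$

In case (b), Lemma 5.4 in $\mathbb Z^{d+1}$ gives

$$
b=\sum_zP(z)\big(n_{(0,1)}(S)+n_{(z,1)}(S)\big)\ge2|S|^{1/2}.
$$

In case (a), let $S_n$ be the slice of $S$ at time $n$, and let $r=\max_n|S_n|$. Write $P(X,X')=\sum_{x\in X,\,y\in X'}P(x,y)$. Then

$$
b=\sum_n|S_n\setminus S_{n+1}|+\sum_nP(S_n,V\setminus S_{n+1}).
$$

The first sum is at least $r$, and it equals $\sum_n|S_{n+1}\setminus S_n|$. Since $P$ is doubly stochastic, $P(S_n,S_{n+1}\setminus S_n)\le|S_{n+1}\setminus S_n|$. It follows that

$$
b\ge r\qquad\text{and}\qquad b\ge\sum_nP(S_n,V\setminus S_n).
$$

If $r\le\Delta/2$, the second bound gives $b\ge|S|/2$.

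Suppose now that $r>\Delta/2$. There are at least $|S|/r$ nonempty slices. Each contributes at least $1/\Delta$ to the second bound, because the graph is infinite and connected. Therefore

$$
b^3\ge r\cdot\frac\Delta2\cdot\frac{|S|}{r\Delta}=\frac{|S|}2 .
$$

This proves Theorem 2.7. ∎

## Appendix

*Proof of Lemma 5.3.* We use two results on infinite, connected, locally finite transitive graphs.

- There is an absolute constant $\varepsilon\in(0,1]$ such that, if $|B(r)|\le\varepsilon r^2|B(1)|$ for some $r\ge1$, then the growth is at most linear [TT20, Theorem 1.12(i), with $d=1$].
- Every finite nonempty $S$ satisfies $|\partial S|\ge|S|/(2\rho(2|S|))$, where $\rho(s)$ is the least radius of a ball with at least $s$ vertices [LMS08, Lemma 7.2].

Let $m$ be the largest power of two that does not exceed $\max\{1,\Delta/2\}$. Then $\Delta<4m$.

If $|S|\le\Delta/2$, then $|\partial^+S|\ge\Delta|S|/2$.

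If $|S|>\Delta/2$, then $|S|\ge m$. Since $|B(1)|\ge\Delta$, the first result gives $\rho(2|S|)\le2\sqrt{2|S|/(\varepsilon\Delta)}$. At least as many arcs leave $S$ as enter it, so

$$
|\partial^+S|\ge\frac{|\partial S|}2\ge\frac{\sqrt{\varepsilon\Delta|S|}}{12}\ge\frac{\sqrt\varepsilon}{24}\,\Delta\sqrt{|S|/m}.
$$

We may therefore take $a=\sqrt\varepsilon/24$. ∎

*Proof of Lemma 5.4.* Starting from $x\in S$, take steps $z$ until the next step would leave $S$. Do the same with $z'$. There are at most $n_z(S)\,n_{z'}(S)$ possible pairs of endpoints. The pair determines $x$, since it determines the lines $x+\mathbb Rz$ and $x+\mathbb Rz'$. ∎

*Proof of Lemma 6.1.* Expand $\prod_v\big(1+\mathbf 1_{v\in B}(e^{j_v}-1)\big)$. Its expectation is at most

$$
\prod_v\big(1+\eta(e^{j_v}-1)\big)\le\exp\Big(\eta e^D\sum_vj_v\Big),
$$

and $\sum_vj_v=2w(Z)$. ∎

*Proof of Proposition 2.8.* (i) Each vertex opens its matching arc with probability $1/n$, independently of the other vertices. After contracting the cliques, we obtain independent arcs on the hexagonal lattice, with density

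$$
1-(1-1/n)^n\longrightarrow1-e^{-1}<0.64 .
$$

An exploration of the forward cluster needs to examine each edge in only one direction. So this cluster has the law of a bond percolation cluster, as in [CHJK24]. The critical probability of the hexagonal lattice is $1-2\sin(\pi/18)>0.65$ [Wie81].

(ii) Let $B$ contain each vertex independently with probability $\eta=e^{-4M}/4$. Given $B$, open the edges independently as follows:

- a clique edge with no endpoint in $B$ is open with probability $1-e^{-4c}$;
- a matching edge with both endpoints in $B$ is open with probability $\eta^{-2}(1-e^{-2c})$, which is at most one for large $n$;
- all other edges are closed.

An open matching edge touches no other open edge, so all clusters are finite. Unconditionally, the matching edges are independent of each other and open with probability $1-e^{-2c}$. The bound on $\mathbb P(F\subset\bar\omega)$ follows.

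For the other bound, split $F$ into its clique edges $F_1$ and its matching edges $F_2$. The set $F_i$ contains no open edge with probability at most $e^{-2c(F_i)}$. For $i=2$ this follows from independence, and for $i=1$ from Lemma 6.1 with $w=4c$ and $D=4M$. The Cauchy–Schwarz inequality completes the proof. ∎
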